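\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
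\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\title[Mass of minimizing currents with arbitrary boundary multiplicity]{On the mass of area minimizing currents at boundaries with arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an $m$-dimensional area minimizing integral current $T_Q$ in $\RR^{m+n}$ whose boundary is an integral cycle $\Gamma$ taken with multiplicity $Q$. In higher codimension the mass of $T_Q$ can be less than $Q$ times the mass of $T_1$. We show that $\M(T_Q)\geq c\,Q\,\M(T_1)$ for a constant $c>0$ which depends only on $m$ and $n$. Equivalently, the integral and the real Plateau problem have comparable minima. This settles, in every fixed dimension, whether the saving can be arbitrarily large, a question which goes back to Almgren. The estimate was known, by a theorem of R.~Young, with a constant depending on $Q$.

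As consequences, every compactly supported area minimizing current is calibrated up to a dimensional factor, the integral and the real flat norm are equivalent on integral currents, and cycles mod $Q$ lift to integral cycles with a mass bound independent of $Q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In codimension at least two, the Plateau problem with boundary $Q\cur{\Gamma}$ is a different problem for each positive integer $Q$. Its solutions need not be multiples of a solution for $\cur{\Gamma}$, and they can have less mass than such a multiple. For this reason boundary regularity with multiplicity does not follow from the multiplicity one theory of Allard \cite{All}. Fleschler \cite{Fle} proved that at a boundary point of density $Q/2$ a solution has a unique tangent cone, which is an open book. The regularity theory of Fleschler and Resende \cite{FR} rests on this fact. These works describe locally how the $Q$ sheets can differ from each other. They treat one value of $Q$ at a time, and their constants depend on it.

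This paper addresses the global side of the same phenomenon, for all $Q$ at once: how much area can the sheets save by differing from each other? We prove that the saving is at most a dimensional factor, for every boundary and every multiplicity. No smoothness or convexity of the boundary is needed.

\subsection{History}
In 1963 L.~C.~Young \cite{LCY} found a curve in $\RR^4$ whose double bounds less than twice the least area bounded by the curve itself. Morgan \cite{Mor} and White \cite{Whi} gave examples for other multiplicities. Federer \cite{FedR} proved that, as $Q\to\infty$, the least mass bounded by $Q\Gamma$, divided by $Q$, tends to the least mass of a real current with boundary $\Gamma$. He also showed that nothing is saved in dimension one or in codimension one. Almgren asked how large the saving can be \cite[Problem 1.13]{Bro}. His question appears in the same collection as White's problem on boundary regularity with multiplicity \cite[Problem 4.19]{Bro}, which motivates \cite{Fle,FR}.

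The closest earlier result is due to R.~Young \cite{RY}. He proved that the saving is bounded by a constant which depends on the dimensions \emph{and on $Q$}. His proof reduces the problem to quasiminimizing cycles mod $Q$ and applies the uniform rectifiability theorem of David and Semmes \cite{DS}. After division by $Q$ these cycles have multiplicities as small as $1/Q$. They can converge to diffuse currents as $Q\to\infty$, and so the rectifiability estimates degenerate. To our knowledge no bound independent of $Q$ was known, even for curves in $\RR^4$.

\subsection{Results}
We work in the following setting.

\begin{assumption}\label{A:general}
Let $m\geq2$ and $n\geq1$ be integers, and let $\Gamma$ be a compactly supported integral $(m-1)$-current in $\RR^{m+n}$ with $\partial\Gamma=0$. For each integer $Q\geq1$, let $T_Q$ have least mass among the integral currents with boundary $Q\Gamma$.
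\end{assumption}

\begin{mainthm}[Mass bound for arbitrary multiplicity]\label{t:multiples}
There is $c=c(m,n)>0$ such that, under Assumption \ref{A:general},
\[
c\,Q\,\M(T_1)\leq\M(T_Q)\leq Q\,\M(T_1)\qquad\text{for every }Q\geq1.
\]
\end{mainthm}

The upper bound is obvious. The lower bound follows by applying the next theorem to $T_Q/Q$. By Federer's limit formula the two theorems are in fact equivalent.

\begin{mainthm}[Real and integral fillings]\label{t:main}
There is $C=C(m,n)$ with the following property. If $R$ is a compactly supported normal $m$-current in $\RR^{m+n}$ and $\partial R$ is an integral current, then there is an integral current $T$ with
\[
\partial T=\partial R\qquad\text{and}\qquad\M(T)\leq C\,\M(R).
\]
\end{mainthm}

For an integral current $T$, let $\mathcal F_{\RR}(T)$ be the infimum of $\M(T-\partial Y)+\M(Y)$ over normal currents $Y$. Let $\mathcal F_{\ZZ}(T)$ be the same infimum over integral currents $Y$.

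\begin{mainthm}\label{t:consequences}
There is $C=C(m,n)$ such that the following holds for every compactly supported integral $m$-current $T$ in $\RR^{m+n}$.
\begin{enumerate}[a)]
\item If $T$ is area minimizing, there is a smooth closed $m$-form $\omega$ of comass at most $1$ with $\M(T)\leq C\,T(\omega)$.
\item $\mathcal F_{\RR}(T)\leq\mathcal F_{\ZZ}(T)\leq C\,\mathcal F_{\RR}(T)$.
\item If $\partial T=Q\Gamma$ with $\Gamma$ integral, there is an integral cycle $Z\equiv T$ mod $Q$ with $\M(Z)\leq C\,\M(T)$.
\end{enumerate}
\end{mainthm}

As in \cite{Fle}, we can also allow an ambient manifold.

\begin{mainthm}\label{t:manifold}
Let $\Sigma\subset\RR^{m+n}$ be a closed $C^2$ submanifold, and suppose that $\Gamma$ bounds an integral current in $\Sigma$. Then Theorem \ref{t:multiples} holds for the minimizers in $\Sigma$, with $c$ depending only on $m$ and $\Sigma$.
\end{mainthm}

The constants come from a compactness argument. We do not determine their best values, or whether they can be taken independent of $n$.

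We take two ideas from \cite{RY}: to replace the given current by an almost minimizer, and to build the filling by comparing cubical approximations at consecutive scales. The second step costs a definite amount in every cube which carries a definite amount of mass, and the difficulty is to sum these costs over all scales. In place of uniform rectifiability we use two observations.

First, the averages of the tangent projection over dyadic cubes form a bounded martingale, so they are nearly constant in most cubes. In such a cube stationarity makes the mass nearly invariant along a subspace, as in Allard's constancy lemma \cite{AllC} and in \cite{DDG}. This holds for diffuse currents as well.

Second, we minimize a strictly concave function of the multiplicity which is comparable to the mass. This prevents a flat piece from splitting into several sheets. Up to an integral current and a small error, such a piece is then a real multiple of one Lipschitz graph, and this graph has no boundary to fill. To find the graph we adapt the slicing method of Jerrard and Soner, in the form used in \cite{DLS}, to multiplicities which are only defined mod $\ZZ$.

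The proof does not use the main theorems of \cite{RY} or \cite{DS}, nor any regularity theory.

\subsection{Basic definitions}
We set $N=m+n$. The symbol $\lesssim$ denotes an inequality up to a constant which depends only on $N$. All currents are compactly supported, and we follow \cite{Fed} for the terminology. Balls $\bB_r(x)$ are open, and $tB$ is the ball concentric with $B$ with $t$ times its radius. For an integral cycle $\Gamma$, we denote by $\FV_{\ZZ}(\Gamma)$ the least mass of an integral current with boundary $\Gamma$.

For a normal current $Y$ and a Lipschitz function $u$, the slices are
\[
\langle Y,u,t\rangle=\partial(Y\res\{u<t\})-(\partial Y)\res\{u<t\}.
\]
They satisfy $\int\|\langle Y,u,t\rangle\|(A)\,dt\leq\Lip(u)\|Y\|(A)$ for every Borel set $A$. We always choose $t$ outside the null set of exceptional values. Slices and restrictions of integral currents are then integral.

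A current is \emph{$\ell$-cubical} if it is a real linear combination of faces of the grid $\ell\ZZ^N$. The cubes $L$ of a grid are half-open. We write $\ell(L)$ for the side of $L$, $x_L$ for its center, and $L^*$ for the closed concentric cube of side $30\ell(L)$.

\subsection{Structure of the paper}
\begin{itemize}
\item In Section 2, we collect a local form of the deformation theorem, basic facts on local fillings, and a lemma on $BV$ functions.
\item In Section 3, we introduce a penalized problem and reduce all the theorems to a density bound and an improvement lemma.
\item In Section 4, we estimate an integral filling by fillings in smaller balls and by a sum over cubes.
\item In Section 5, we construct competitors and prove the density bound.
\item In Section 6, we prove the Lipschitz approximation.
\item In Section 7, we prove the improvement lemma.
\end{itemize}

\section{Preliminaries}

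\subsection{The deformation theorem}
We need the deformation theorem of Federer and Fleming in a linear and local form. Similar versions are used in \cite{DS,RY}.

\begin{lemma}\label{l:deformation}
Let $\ell>0$, and let $\mathscr L$ be a list of at most $20$ normal currents which contains the boundary of each of its members. There are linear operators $\Pi$ and $H$ on the span of $\mathscr L$ such that, for every $Y$ in the span:
\begin{enumerate}[a)]
\item $\Pi Y$ is $\ell$-cubical, $HY$ is normal, $\partial\Pi Y=\Pi\partial Y$, and $Y-\Pi Y=\partial HY+H\partial Y$.
\item If $Y$ is $\ell$-cubical, then $\Pi Y=Y$. If $Y$ is integral, so are $\Pi Y$ and $HY$. If $Y$ is real rectifiable, so is $HY$.
\item $\Pi Y$ and $HY$ are supported in the closed cubes of the grid which meet $\spt Y$.
\item If $Y\in\mathscr L$, then $\|\Pi Y\|(\overline L)+\ell^{-1}\|HY\|(\overline L)\lesssim\|Y\|(3\overline L)$ for every cube $L$ of the grid.
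\end{enumerate}
\end{lemma}

\begin{proof}
For $k=N,\dots,1$, project each $k$-face $F$ radially onto its boundary from a center $z$ in its middle half. Apply this projection to the images, under the previous steps, of the currents of dimension $d<k$. The $d$-dimensional Jacobian at $x$ is $\lesssim(\ell/|x-z|)^d$, and this quantity has bounded mean in $z$. By Chebyshev's inequality we can choose $z$, separately in each face, so that
\[
\int_F(\ell/|x-z|)^d\,d\|Y'\|(x)\lesssim\|Y'\|(F)
\]
for the image $Y'$ of each member of $\mathscr L$ of dimension $d<k$. The push-forwards and the affine homotopies are then well defined and satisfy the usual formulas \cite[4.2.2]{Fed}. We let $HY$ be the sum of the homotopies applied to $Y$.

When a $d$-current $Y$ reaches the $d$-skeleton, it is given on each $d$-face by a $BV$ function $f$. Subtract the homotopy of its boundary under the projections of the $d$-faces. The result has boundary in the $(d-1)$-skeleton, so it is cubical by the constancy theorem. We call it $\Pi Y$. By the integrability above, the subtracted homotopy has mass $o(\varepsilon^d)$ in $\bB_\varepsilon(z)$. Hence the coefficient of $\Pi Y$ on $F$ is the Lebesgue value $f(z)$. When choosing $z$ we also require $|f(z)|\lesssim\ell^{-d}\int_F|f|$ for each $d$-dimensional member of $\mathscr L$. All the conclusions follow, since points move only inside closed cubes.
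\end{proof}

\subsection{Local fillings}
For an integral $(m-1)$-cycle $\Gamma$ and a ball $B$, we define
\[
\FV(\Gamma,B):=\inf\{\|T\|(B):\ T\text{ is integral and }\partial T=\Gamma\text{ in }B\}.
\]
This quantity is subadditive in $\Gamma$ and increasing in $B$. It vanishes only if $\Gamma=0$ in $B$. Hence there is always a competitor with $\|T\|(B)\leq2\FV(\Gamma,B)$, which we call a \emph{local filling} in $B$.

\begin{lemma}\label{l:elementary}
Let $B$ be a ball of radius $r$.
\begin{enumerate}[a)]
\item $\FV(\Gamma,B)\lesssim r\,\|\Gamma\|(\frac32B)$.
\item If $\spt\Gamma\subset\frac12B$, then $\FV_{\ZZ}(\Gamma)\lesssim\FV(\Gamma,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a), restrict $\Gamma$ to a ball $tB$ with $1<t<3/2$, chosen so that the slice has mass $\lesssim r^{-1}\|\Gamma\|(\frac32B)$. The slice bounds, in the sphere, an integral current of mass $\lesssim\|\Gamma\|(\frac32B)$. Take the cone over the resulting cycle. For b), restrict a local filling to a suitable ball $tB$ with $1/2<t<1$, and subtract the cone over its slice.
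\end{proof}

\begin{lemma}[Patching]\label{l:patching}
Let $B_1,\dots,B_k$ be balls with radii $r_1\geq\dots\geq r_k$. There are an integral current $T$ and an open set $U\supset\bigcup_iB_i$ such that
\[
\Gamma-\partial T=\Gamma\res U^c+\sum_i\Gamma_i,\qquad
\M(T)+\sum_ir_i\,\M(\Gamma_i)\lesssim\sum_i\FV(\Gamma,2B_i),
\]
where $\Gamma_i$ is supported outside $\bigcup_{i'<i}B_{i'}$.
\end{lemma}

\begin{proof}
Let $T_i$ be a local filling in $2B_i$, and let $x_i$ be the center of $B_i$. The function $u_i(x)=\min_{i'\leq i}|x-x_{i'}|/r_{i'}$ has Lipschitz constant at most $1/r_i$. Put $u_0=\infty$. For $t\in(1,2)$ define
\[
A_i=\{u_i<t\leq u_{i-1}\}\subset tB_i,\qquad U=\{u_k<t\},\qquad T=\sum_iT_i\res A_i.
\]
The current $\Gamma_i=\Gamma\res A_i-\partial(T_i\res A_i)$ is supported in $\overline{A_i}$, and it equals $\langle T_i,u_{i-1},t\rangle-\langle T_i,u_i,t\rangle$. Thus $\int_1^2r_i\M(\Gamma_i)\,dt\leq2\|T_i\|(2B_i)$. Sum over $i$ and choose $t$.
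\end{proof}

\subsection{Functions with almost integer jumps}

\begin{lemma}\label{l:BV}
Let $U\subset\RR^m$ be a ball and $f\in BV(U)$. Assume that $\partial(f\cur U)=A+\sigma$ in $U$, where $A$ is an integer rectifiable current and $\sigma$ has finite mass.
\begin{enumerate}[a)]
\item $|D(\varphi\circ f)|(U)\leq\Lip(\varphi)\M(\sigma)$ for every smooth $1$-periodic $\varphi:\RR\to\mathbb C$.
\item There are an integer valued $g\in BV(U)$ and a number $\vartheta\in[-\frac12,\frac12]$ such that $\|f-g-\vartheta\|_{BV(U)}\leq C(U)\M(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The diffuse part of $Df$ gives no mass to rectifiable $(m-1)$-dimensional sets, so it is bounded by $\|\sigma\|$. On the jump set, $A$ is tangent to the jump set and has integer multiplicity. Hence $\dist(f^+-f^-,\ZZ)\,\HH^{m-1}\leq\|\sigma\|$ there. Part a) now follows from the chain rule \cite[Theorem 3.96]{AFP}.

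By the theorem of D\'avila and Ignat \cite{DI}, every $u\in BV(U,\mathbb S^1)$ can be written as $e^{i\psi}$ with $|D\psi|(U)\leq2|Du|(U)$. Apply this to $u=e^{2\pi if}$. After adding a multiple of $2\pi$, we can assume that the mean $\vartheta$ of $\psi/2\pi$ lies in $[-\frac12,\frac12]$. Part b) follows, with $g=f-\psi/2\pi$, from a) and the Poincar\'e inequality.
\end{proof}

\section{Main reductions}

\subsection{A penalized problem}
Fix the weight
\[
h(t)=t+\frac{t}{1+t},\qquad t\geq0.
\]
It is increasing, strictly concave, subadditive and $2$-Lipschitz, and $t\leq h(t)\leq2t$. Let $\mathscr A$ be the class of real rectifiable normal $m$-currents whose boundary is integral. Suppose that $R\in\mathscr A$ is carried by the rectifiable set $\mathcal M$ with multiplicity $\theta>0$. Given a length $\tau>0$, we set
\begin{equation}\label{e:mu}
\mu:=h(\theta)\,\HH^m\res\mathcal M+\tau\|\partial R\|,\qquad\E(R):=\mu(\RR^N).
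\end{equation}
The functional $\E$ is subadditive. Under a Lipschitz map, each of its two terms is at most the integral of the corresponding Jacobian against the corresponding part of $\mu$. Equality holds for diffeomorphisms.

\begin{assumption}[Almost minimizer]\label{A:min}
Let $\tau>0$, $0<\lambda\leq1$, $R\in\mathscr A$ and $\Gamma=\partial R$. We assume that
\begin{equation}\label{e:min}
\E(R)\leq\E(R')+\lambda\M(P)+\lambda\tau^m
\end{equation}
whenever $R'\in\mathscr A$, $P$ is integral and $\partial R'+\partial P=\Gamma$.
\end{assumption}

This assumption is invariant under dilations, provided $\tau$ is dilated as well. We will control the two finite quantities
\[
\DD(s):=\sup_xs^{-m}\mu(\bB_s(x)),\qquad\FF(s):=\sup_xs^{-m}\FV(\Gamma,\bB_s(x)).
\]
There is $C_1=C_1(N)\geq1$ such that
\begin{equation}\label{e:doubling}
\DD(s')\leq C_1\DD(s)\quad\text{and}\quad\FF(s')\leq C_1\FF(s)\qquad\text{for }s\leq s'\leq4s.
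\end{equation}
The first inequality follows by covering. For the second, let $B$ have radius $s'$, and cover $\frac32B$ by a bounded number of balls of radius $s/2$. Lemma \ref{l:patching} gives $T$ with $\M(T)+s\|\Gamma-\partial T\|(\frac32B)\lesssim\FF(s)s^m$. Now apply Lemma \ref{l:elementary} a) to $\Gamma-\partial T$.

The next two statements are proved in Sections 5 and 7.

\begin{proposition}[Density bound]\label{p:density}
There is $D=D(N)\geq1$ such that, under Assumption \ref{A:min} with $\lambda\leq1/D$,
\[
\FF(\tau)\leq D\qquad\text{and}\qquad\DD(s)\leq D\,(1+\lambda\FF(s))\quad\text{for every }s\geq\tau.
\]
\end{proposition}

\begin{lemma}[Improvement lemma]\label{l:improvement}
For every $\delta>0$ there is $C_\delta=C(N,\delta)\geq1$, and for every $K\geq1$ there is $\lambda_0=\lambda_0(N,\delta,K)>0$, with the following property. Let $R$ satisfy Assumption \ref{A:min} with $\lambda\leq\lambda_0$. Let $B$ be a ball of radius $r\geq\tau$, and assume that $\FF(s)\leq K$ for $\tau\leq s\leq2r$. Then
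\[
\FV(\Gamma,B)\leq(C_\delta+\delta K)\,\mu(2B).
\]
\end{lemma}

\subsection{Proof of Theorem \ref{t:main}}
We choose the parameters in the following order:
\[
\delta=(2^{m+2}C_1D)^{-1},\quad K_1=2^{m+2}DC_\delta,\quad K=C_1K_1,\quad\lambda=\min\{\lambda_0,1/K\}.
\]
All of them depend only on $N$, and $\lambda\leq1/D$.

\medskip\noindent\textbf{We show that $\FV_{\ZZ}(\partial R)\lesssim\E(R)$ under Assumption \ref{A:min}.}
We claim that $\FF(s)\leq K_1$ for all $s\geq\tau$. This holds for $s=\tau$ by Proposition \ref{p:density}. Suppose that it holds on $[\tau,r]$. By \eqref{e:doubling} we have $\FF\leq K$ on $[\tau,4r]$, and therefore $\DD\leq2D$ on that interval. For $s\in[r,2r]$, Lemma \ref{l:improvement} gives
\[
\FF(s)\leq2^{m+1}D\,(C_\delta+\delta C_1K_1)=K_1.
\]
The claim follows by induction. Lemma \ref{l:improvement} therefore applies to every ball of radius at least $\tau$. We apply it to a ball with $\spt R\subset\frac12B$, and conclude with Lemma \ref{l:elementary} b).

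\medskip\noindent\textbf{We conclude.}
Let $R_0$ be a normal current with integral boundary $\Gamma_0$, and let $\tau>0$. Define
\[
I:=\inf\{\E(R)+\lambda\M(P):\ R\in\mathscr A,\ P\text{ integral},\ \partial R+\partial P=\Gamma_0\}.
\]
Lemma \ref{l:deformation} with $\ell=\tau$ provides the competitor $(\Pi R_0,H\Gamma_0)$. Hence $I\lesssim\M(R_0)+\tau\M(\Gamma_0)$. Choose a competitor $(R,P)$ whose value is at most $I+\lambda\tau^m$. Then $R$ satisfies Assumption \ref{A:min}, and so
\[
\FV_{\ZZ}(\Gamma_0)\leq\M(P)+\FV_{\ZZ}(\partial R)\lesssim\lambda\M(P)+\E(R)\lesssim\M(R_0)+\tau\M(\Gamma_0)+\tau^m.
\]
Let $\tau\to0$. \qed

\subsection{Consequences of Theorem \ref{t:main}}

\begin{proof}[Proof of Theorem \ref{t:consequences}]
By the Hahn--Banach theorem, the least mass of a normal current with boundary $\partial T$ is the supremum of $T(\omega)$ over smooth closed forms of comass at most $1$; see \cite{FedR}. This gives a). For c), apply Theorem \ref{t:main} to $T/Q$ to obtain an integral current $T'$, and put $Z=T-QT'$.

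For b), let $Y$ be normal and put $I=\cur{0,1}$. The current $I\times(T-\partial Y)+\partial I\times Y$ in $\RR\times\RR^N$ has the integral boundary $\partial(I\times T)$. Theorem \ref{t:main} gives an integral current $Z$ with the same boundary and with $\M(Z)\lesssim\M(T-\partial Y)+\M(Y)$. Let $x_0$ be the first coordinate and $\pi$ the projection onto $\RR^N$. For almost every $t\in(0,1)$,
\[
T=\pi_\#\langle Z,x_0,t\rangle-\partial\pi_\#(Z\res\{x_0<t\}).
\]
A suitable choice of $t$ gives $\mathcal F_{\ZZ}(T)\leq2\M(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:manifold}]
Fix $\varepsilon>0$ and a finite union $\Omega$ of closed cubes, from a grid whose cubes have diameter less than $\varepsilon$, such that $\Omega$ contains the $2\varepsilon$-neighborhood of $\Sigma$ and has a Lipschitz retraction onto $\Sigma$. Theorem \ref{t:main} gives an integral current $T$ in $\RR^N$ with $\partial T=\Gamma$ and $\M(T)\lesssim\M(T_Q)/Q$. Restrict $T$ to the $t$-neighborhood of $\Sigma$, where $t<\varepsilon$ is chosen so that the slice $\Gamma'$ has mass at most $\M(T)/\varepsilon$. The restriction has boundary $\Gamma+\Gamma'$.

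Since $\Gamma$ bounds in $\Sigma$, the cycle $\Gamma'$ bounds an integral current in the $\varepsilon$-neighborhood of $\Sigma$. By Lemma \ref{l:deformation}, $\Pi\Gamma'$ then bounds an integral cubical current in $\Omega$. The integral cubical boundaries in $\Omega$ form a finitely generated free abelian group, so $\partial$ has an additive right inverse on them. Hence $\Pi\Gamma'$ has an integral filling in $\Omega$ of mass at most $C(\Omega)\M(\Gamma')$. Adding $H\Gamma'$, we get the same for $\Gamma'$. We have thus filled $\Gamma$ in $\Omega$ with mass at most $C(\Sigma)\M(T)$, and it remains to apply the retraction.
\end{proof}

\section{The localization estimate}

This section uses no minimality. Fix $\tau>0$, and put $\Lambda=1000N$ and $\ell_j=2^j\tau$. The cubes of \emph{generation} $j\geq0$ are those of the grid $\ell_j\ZZ^N$. For a cube $L$ we set $B_L=\bB_{\Lambda\ell(L)}(x_L)$.

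Let $B$ be a ball of radius $r\geq\Lambda^2\tau$. We denote by $\mathscr G(B)$ the family of the cubes with $\ell(L)\leq r/\Lambda^2$ whose closure meets $\frac32B$. These cubes satisfy $L^*\subset B_L\subset2B$.

\begin{proposition}\label{p:localization}
There is $\eta=\eta(N)>0$ with the following property. Let $\Gamma$ be an integral $(m-1)$-cycle. Let $P$ be an integral current and $X$ a normal current such that $\partial X+\partial P=\Gamma$ in $2B$. Call $L\in\mathscr G(B)$ \emph{heavy} if $\|X\|(L^*)\geq\eta\,\ell(L)^m$.

Let $\mathscr B$ be a finite family of balls with radii at least $\tau$. Let $\mathscr U$ be the family of heavy cubes $L$ for which $B_L$ is contained in no member of $\mathscr B$. Then there are disjoint balls $B_1,\dots,B_k\in\mathscr B$ such that
\begin{equation}\label{e:localization}
\begin{split}
\FV(\Gamma,B)\lesssim{}&\|X\|(2B)+\|P\|(2B)+\tau\|\Gamma\|(2B)\\
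&+\sum_i\FV(\Gamma,6B_i)+\sum_{L\in\mathscr U}\|X\|(L^*).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
\textbf{We patch the local fillings.}
By Vitali's selection there are disjoint balls $B_i\in\mathscr B$, with nonincreasing radii $r_i$, such that every $B'\in\mathscr B$ lies in some $3B_i$ with $r_i$ at least the radius of $B'$. Define
\[
\rho(x):=\frac4\Lambda\max_{B'\in\mathscr B}\dist(x,\RR^N\setminus B'),
\]
with $\rho=0$ if $\mathscr B$ is empty. The oscillation of $\rho$ on any $L^*$ is at most $\ell(L)/8$. If $B_L$ lies in a member of $\mathscr B$, then $\rho>\ell(L)$ on $L$.

Apply Lemma \ref{l:patching} to the balls $3B_i$, and put $\Gamma'=\Gamma-\partial T$. The function $\rho$ vanishes outside $U$. Also $\rho\leq r_i$ on $\spt\Gamma_i$, because a member of $\mathscr B$ with radius larger than $r_i$ lies in $3B_{i'}$ for some $i'<i$. Setting $T^\circ=T-P$, we get
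\begin{equation}\label{e:patched}
\|T^\circ\|(2B)+\int_{2B}(\rho+\tau)\,d\|\Gamma'\|\lesssim\|P\|(2B)+\tau\|\Gamma\|(2B)+\sum_i\FV(\Gamma,6B_i).
\end{equation}
The integral cycle $\Gamma^\circ=\Gamma-\partial P$ equals $\partial T^\circ+\Gamma'$ everywhere, and it equals $\partial X$ in $2B$.

\medskip\noindent\textbf{We compare consecutive scales.}
Let $\mathscr L=\{X,\partial X,T^\circ,\partial T^\circ,\Gamma',0\}$, and let $\Pi_j,H_j$ be the operators of Lemma \ref{l:deformation} for $\mathscr L$ and $\ell_j$. Let $\Pi_j'$ be the operator at the scale $\ell_j$ for the list of the currents $(H_{j+1}-H_j)Y$, $Y\in\mathscr L$, and their boundaries. Define $V_j=\Pi_j'(H_{j+1}-H_j)$. Since $\Pi_j'$ fixes $\ell_j$-cubical currents,
\begin{equation}\label{e:homotopy}
\Pi_jY-\Pi_{j+1}Y=\partial V_jY+V_j\partial Y
\end{equation}
for every $Y$ in the span of $\mathscr L$. The current $V_jY$ is $\ell_j$-cubical, and it is integral if $Y$ is. For $Y\in\mathscr L$ and $L$ of generation $j$, Lemma \ref{l:deformation} d) gives
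\begin{equation}\label{e:localbounds}
\|\Pi_jY\|(\overline L)+\|\Pi_{j+1}Y\|(\overline L)+\ell_j^{-1}\|V_jY\|(5\overline L)\lesssim\|Y\|(L^*).
\end{equation}
We will also use that the coefficients of the boundary of a cubical current are bounded by sums of the adjacent coefficients.

Let $L\in\mathscr G(B)$ have generation $j$. By Lemma \ref{l:deformation} c) we have $V_j\Gamma^\circ=V_j\partial X$ on $\overline L$. Hence \eqref{e:homotopy} and \eqref{e:localbounds} give
\begin{equation}\label{e:heavy}
\|V_j\Gamma^\circ\|(\overline L)\leq C_2\|X\|(L^*),\qquad C_2=C_2(N).
\end{equation}
The left side is either zero or at least $\ell_j^m$, because $V_j\Gamma^\circ$ is integral and cubical. We choose $\eta=1/C_2$. Then $V_j\Gamma^\circ$ vanishes on $\overline L$ unless $L$ is heavy.

\medskip\noindent\textbf{We assemble the filling.}
Let $J$ be the largest generation in $\mathscr G(B)$. For $j<J$, let $U_j$ be the union of the cubes of generation $j$ on which $\rho>\ell_j$, and put $U_J=\emptyset$. These sets decrease with $j$. We have
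\[
\Gamma^\circ-\Pi_J\Gamma^\circ=\partial\Big(H_0\Gamma^\circ+\sum_{j<J}V_j\Gamma^\circ\Big),\qquad
H_0\Gamma^\circ=H_0\Gamma'+T^\circ-\Pi_0T^\circ-\partial H_0T^\circ.
\]
On $U_j$ we write $V_j\Gamma^\circ=V_j\Gamma'+V_j\partial T^\circ$. By \eqref{e:homotopy},
\[
(V_j\partial T^\circ)\res U_j=(\Pi_jT^\circ-\Pi_{j+1}T^\circ)\res U_j-Z_j-\partial\big((V_jT^\circ)\res U_j\big),
\]
where $Z_j:=(\partial V_jT^\circ)\res U_j-\partial((V_jT^\circ)\res U_j)$. We discard the terms which are boundaries, and sum by parts in $j$. This shows that $\Gamma-\Pi_J\Gamma^\circ$ is the boundary of the integral current $(\mathrm I)+(\mathrm{II})+(\mathrm{III})-(\mathrm{IV})$, where
\begin{align*}
(\mathrm I)&=P+T^\circ+H_0\Gamma'-(\Pi_0T^\circ)\res U_0^c,
&(\mathrm{II})&=\sum_{j<J}(V_j\Gamma^\circ)\res U_j^c,\\
(\mathrm{III})&=\sum_{j<J}(V_j\Gamma')\res U_j,
&(\mathrm{IV})&=\sum_{j<J}\big[(\Pi_{j+1}T^\circ)\res(U_j\setminus U_{j+1})+Z_j\big].
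\end{align*}

\noindent\textbf{We estimate the masses in $B$.}
The term $(\mathrm I)$ is controlled by the right side of \eqref{e:patched}.

A heavy cube of generation $j$ in $U_j^c$ belongs to $\mathscr U$. By \eqref{e:heavy}, the mass of $(\mathrm{II})$ is therefore $\lesssim\sum_{L\in\mathscr U}\|X\|(L^*)$.

If $L\subset U_j$ has generation $j$, then $\rho\geq\ell_j/2$ on $L^*$. By \eqref{e:localbounds}, the mass of $(\mathrm{III})$ is
\[
\lesssim\sum_j\ell_j\,\|\Gamma'\|\big(2B\cap\{\rho\geq\ell_j/2\}\big)\lesssim\int_{2B}\rho\,d\|\Gamma'\|.
\]

The $j$-th summand of $(\mathrm{IV})$ has mass $\lesssim\|T^\circ\|(L^*)$ in each cube $L$ of generation $j$. It vanishes in $L$ unless $L\subset U_j\setminus U_{j+1}$ or $5L$ meets both $U_j$ and $U_j^c$. If $j<J-1$, then in either case $\ell_j/2\leq\rho\leq3\ell_j$ on $L^*$. The sets $\{\ell_j/2\leq\rho\leq3\ell_j\}$ have bounded overlap. Thus the mass of $(\mathrm{IV})$, including the single summand $j=J-1$, is $\lesssim\|T^\circ\|(2B)$.

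Finally, $\Pi_J\Gamma^\circ=\partial\Pi_JX$ in $\frac32B$. Its mass there is $\lesssim\ell_J^{-1}\|X\|(2B)$, and $r\lesssim\ell_J$. Lemma \ref{l:elementary} a) gives $\FV(\Pi_J\Gamma^\circ,B)\lesssim\|X\|(2B)$. Together with \eqref{e:patched}, these estimates prove \eqref{e:localization}.
\end{proof}

\section{Competitors and the density bound}

Throughout this section $R$ satisfies Assumption \ref{A:min}. A competitor may have a different boundary, and we pay for the change by means of a local filling.

\begin{lemma}[Lipschitz deformations]\label{l:comparison}
Let $B$ be a ball, and let $\Phi:\RR^N\to\RR^N$ be $3$-Lipschitz and equal to the identity outside a compact subset of $B$. For every integral $m$-current $P$,
\[
\E(R)-\E(\Phi_\#R-P)\lesssim\lambda\big(\M(P)+\FV(\Gamma,B)+\tau^m\big).
\]
\end{lemma}

\begin{proof}
Let $T$ be a local filling in $B$. The current $\Gamma-\partial T$ is fixed by $\Phi_\#$, so $\Gamma-\Phi_\#\Gamma=\partial(T-\Phi_\#T)$. Moreover $\M(T-\Phi_\#T)\lesssim\|T\|(B)$. Apply \eqref{e:min} to the currents $\Phi_\#R-P$ and $P+T-\Phi_\#T$.
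\end{proof}

\begin{lemma}[Rounding]\label{l:rounding}
Let $k\geq\Lambda$, and let $B$ be a ball of radius $s\geq k\tau$. Then
\[
\mu(B)\lesssim(k^{-1}+\lambda)\,\mu(4B)+\min\{\|R\|(4B),\,k^Ns^m\}+\lambda\FV(\Gamma,4B)+\lambda\tau^m,
\]
with a constant independent of $k$.
\end{lemma}

\begin{proof}
Let $T$ be a local filling in $4B$. Apply Lemma \ref{l:deformation} to $R,\Gamma,T,\partial T$ with $\ell=s/k\geq\tau$. Write $\Pi R=P_1+R_1$, where $P_1$ is obtained by rounding each coefficient toward zero. The coefficients of $R_1$ have modulus less than $1$ and at most that of the coefficients of $\Pi R$. Hence
\begin{equation}\label{e:R1}
\|R_1\|(2B)+\tau\|\partial R_1\|(2B)\lesssim\min\{\|R\|(4B),\,k^Ns^m\}.
\end{equation}
Let $B'=tB$ with $1<t<2$, and denote by $\langle Y\rangle$ the slice of $Y$ on $\partial B'$. Define
\[
R'=R\res(B')^c+R_1\res B'-\langle HR\rangle,\qquad P=(T-\Pi T+P_1)\res B'+\langle HT\rangle.
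\]
The homotopy formula for $R$ gives
\[
R-R'=(P_1+H\Gamma)\res B'+\partial\big((HR)\res B'\big).
\]
In $3B$ we have $H\Gamma=H\partial T=T-\Pi T-\partial HT$. It follows that $\partial R'+\partial P=\Gamma$. Since $\partial H\Gamma=\Gamma-\Pi\Gamma$, the last display also gives
\[
\partial R'=\Gamma\res(B')^c+(\partial R_1)\res B'-\langle P_1\rangle-\langle H\Gamma\rangle.
\]
We have $\ell/s=1/k$ and $\tau/s\leq1/k$. So we can choose $t$ such that
\[
\M(\langle HR\rangle)+\tau\M(\langle H\Gamma\rangle)+\tau\M(\langle P_1\rangle)\lesssim k^{-1}\mu(4B),\qquad\M(P)\lesssim\|T\|(4B)+\mu(4B).
\]
Now insert $R'$ and $P$ in \eqref{e:min}, cancel $\mu((B')^c)$, and use \eqref{e:R1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:density}]
By Lemma \ref{l:rounding} and \eqref{e:doubling},
\[
\DD(s)\lesssim(k^{-1}+\lambda)\DD(s)+k^N+\lambda\FF(s)\qquad\text{for }s\geq k\tau.
\]
Fix $k=k(N)$ large, and let $\lambda$ be small. We can absorb the first term and obtain $\DD(s)\lesssim1+\lambda\FF(s)$ for $s\geq k\tau$.

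Lemma \ref{l:elementary} a) gives $\FF(s)\lesssim(s/\tau)\DD(s)$ for all $s$. Absorbing once more at $s=k\tau$, we get $\DD(k\tau)\lesssim1$. Therefore $\DD(s)\lesssim1$ for $\tau\leq s\leq k\tau$, and $\FF(\tau)\lesssim1$.
\end{proof}

\section{Lipschitz approximation}

The two parts of the measure $\mu$ in \eqref{e:mu} are mutually singular. We define a matrix field $S$, $\mu$-almost everywhere, as the orthogonal projection onto the tangent plane of $R$ on the first part, and onto the tangent plane of $\Gamma$ on the second part. For a Borel set $A$, let $S_A$ be the $\mu$-average of $S$ over $A$, with $S_A=0$ if $\mu(A)=0$.

\begin{definition}\label{d:flat}
A ball $B$ of radius $r$ is \emph{$\delta$-flat} if $\mu(B)\geq\frac12\eta\Lambda^{-m}r^m$ and there are an integral current $P$ and a normal current $X$ such that
\[
\partial X+\partial P=\Gamma\ \text{ in }12B,\qquad\|P\|(12B)\leq\omega_m(30r)^m,\qquad\|X\|(12B)\leq\delta r^m.
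\]
Here $\omega_m$ is the volume of the unit ball of $\RR^m$.
\end{definition}

\begin{proposition}\label{p:flat}
For every $\delta>0$ there is $M=M(N,\delta)\geq12\Lambda$ with the following property. Let $R$ satisfy Assumption \ref{A:min}, let $\ell\geq M\tau$, and let $B=\bB_{M\ell}(x_0)$. Assume that:
\begin{enumerate}[i)]
\item $\mu(\bB_{\Lambda\ell}(x_0))\geq\eta\ell^m$, and $\DD(s)\leq2D$ for $\tau\leq s\leq M\ell$;
\item $\lambda\big(\FV(\Gamma,B)+\mu(B)+\ell^m\big)\leq\ell^m/M$;
\item there are a symmetric matrix $0\leq\overline S\leq\mathrm{Id}$ and finitely many disjoint Borel sets $A_i$ of diameter at most $\ell/M$, which cover $B$, such that
\[
\sum_i\mu(A_i)\,|S_{A_i}-\overline S|^2\leq\ell^m/M.
\]
\end{enumerate}
Then $\bB_r(x_0)$ is $\delta$-flat for some $r\in[\Lambda\ell,M\ell/12]$.
\end{proposition}

\begin{proof}
Normalize $x_0=0$ and $\ell=1$. Suppose that $R_j$ is a sequence of counterexamples with $M_j\to\infty$. We attach the index $j$ to all the associated objects, and we pass to subsequences without mention. We have $\tau_j\to0$, $\overline S_j\to\overline S$ and $\mu_j\rightharpoonup\mu_\infty$. By i),
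\[
\mu_\infty(\overline{\bB}_\Lambda)\geq\eta,\qquad\mu_\infty(\bB_s(x))\leq2Ds^m\quad\text{for all }x\text{ and }s.
\]
Test against a Lipschitz function, and replace it by a constant on each $A_i$. By iii) and the Cauchy--Schwarz inequality, we obtain $S_j\mu_j\rightharpoonup\overline S\mu_\infty$.

\medskip\noindent\textbf{The limit is invariant along an $m$-plane.}
Let $\xi$ be a smooth compactly supported vector field. For small $t$,
\[
\E\big((\mathrm{id}+t\xi)_\#R_j\big)-\E(R_j)=t\int S_j:D\xi\,d\mu_j+O(t^2),
\]
uniformly in $j$. By Lemma \ref{l:comparison} and ii), the left side is at least $-o(1)$ as $j\to\infty$. Let $j\to\infty$, and then let $t\to0$ with either sign. We get $\int\overline S:D\xi\,d\mu_\infty=0$. Thus $\mu_\infty$ is invariant under translations in the range $W$ of $\overline S$. The growth bound implies $\dim W\leq m$.

We claim that $\tr\overline S>m-1$. Otherwise $\|R_j\|\leq(\tr S_j-m+1)\mu_j\rightharpoonup0$. Lemma \ref{l:rounding} and ii) then give $\mu_\infty(\bB_s)\lesssim k^{-1}s^m$ for all $s$ and all $k\geq\Lambda$. This contradicts $\mu_\infty\neq0$.

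Since $\overline S\leq\mathrm{Id}$, we conclude that $\dim W=m$. Hence $\mu_\infty$ is the product of $\HH^m\res W$ and a measure on $W^\perp$. The total mass $\alpha$ of the latter is finite by the growth bound, and $\alpha\omega_m\Lambda^m\geq\eta$.

The blow-downs of $\mu_\infty$ converge to $\alpha\HH^m\res W$. Choose $r_j\to\infty$ slowly, with $30r_j\leq M_j$, and rescale $R_j$ by $1/r_j$. Keeping the same notation, we have
\begin{equation}\label{e:blowdown}
\mu_j\rightharpoonup\alpha\HH^m\res W,\qquad\tau_j\to0,\qquad\lambda_j\big(1+\FV(\Gamma_j,\bB_{30})\big)\to0.
\end{equation}
It is enough to show that $\bB_1$ is $\delta$-flat for large $j$. The lower bound on $\mu_j(\bB_1)$ follows from \eqref{e:blowdown}.

\medskip\noindent\textbf{The projected multiplicity is almost constant mod $\ZZ$.}
We use coordinates $(x,y)\in W\times W^\perp$. Let $\p$ be the projection onto $W$, and let $U_\varrho=\{x\in W:|x|<\varrho\}$. Choose $\kappa_j\to0$ so slowly that
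\begin{equation}\label{e:slab}
\mu_j(\{|x|\leq20,\ \kappa_j\leq|y|\leq20\})=o(\kappa_j).
\end{equation}
There is $t_j\in(\kappa_j,2\kappa_j)$ such that $\langle R_j,|y|,t_j\rangle$ has mass $o(1)$ over $U_{20}$. Put $\hat R_j=R_j\res\{|y|<t_j\}$, and write $\p_\#\hat R_j=f_j\cur W$. In $U_{20}$, the boundary of this current is the sum of an integer rectifiable current and a current of mass $o(1)$. By Lemma \ref{l:BV} b),
\[
f_j=g_j+\vartheta+e_j\quad\text{in }U_{20},\qquad\|e_j\|_{BV(U_{20})}\to0.
\]
Here $g_j$ is integer valued, and $\vartheta\in[-\frac12,\frac12]$ is independent of $j$. The integrals $\int_{U_{20}}|g_j|$ are bounded.

\medskip\noindent\textbf{We compare with a flat disk.}
Choose $\varrho_j\in(13,14)$ such that the slices $\langle\hat R_j,|x|,\varrho_j\rangle$ have bounded mass. Put $\Omega_j=U_{\varrho_j}$ and $\bC_j=\Omega_j\times\{|y|<t_j\}$. Let $\chi_j$ be equal to $1$ on $\Omega_j$ and to $0$ outside $U_{\varrho_j+t_j}$, with $0\leq\chi_j\leq1$ and $\Lip(\chi_j)\leq1/t_j$. Define
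\[
\Phi_j(x,y)=\big(x,\ y-\chi_j(x)\min\{1,(2t_j/|y|-1)_+\}\,y\big).
\]
This map is $3$-Lipschitz and equals $\p$ on $\bC_j$. By \eqref{e:blowdown} and \eqref{e:slab}, the set of points outside $\bC_j$ which it moves has $\mu_j$-measure $o(1)$. Consider the competitor
\[
R_j'=(\Phi_j)_\#R_j-g_j\cur{\Omega_j}=(\vartheta+e_j)\cur{\Omega_j}+(\Phi_j)_\#(R_j\res\bC_j^c).
\]
Its boundary is $(\Phi_j)_\#(\Gamma_j\res\bC_j^c)$ plus a current of bounded mass. Since $\tau_j\to0$,
\[
\E(R_j')\leq h(|\vartheta|)\,|\Omega_j|+\mu_j(\bC_j^c)+o(1).
\]
Lemma \ref{l:comparison} and \eqref{e:blowdown} now give
\begin{equation}\label{e:upper}
\mu_j(\bC_j)\leq h(|\vartheta|)\,|\Omega_j|+o(1).
\end{equation}
In particular $\vartheta\neq0$, because $\alpha>0$.

\medskip\noindent\textbf{Most fibers contain essentially one point.}
Let $J\p\leq1$ be the Jacobian of $\p$ on the set $\mathcal M_j$ which carries $R_j$. For almost every $x\in\Omega_j$, the fiber of $\mathcal M_j\cap\bC_j$ over $x$ is countable and $J\p>0$ at its points. Let $a_1(x),a_2(x),\dots$ be their multiplicities, signed according to the orientation of $W$ and listed by decreasing modulus. Put $a=\sum_i|a_i|$. We have $\sum_ia_i=f_j$, so
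\[
a\geq\dist(f_j,\ZZ)\geq|\vartheta|-|e_j|,\qquad\sum_ih(|a_i|)\geq h(a)\geq h(|\vartheta|)-2|e_j|.
\]
On the other hand, the area formula gives
\[
\int_{\Omega_j}\sum_ih(|a_i|)\,dx=\int_{\mathcal M_j\cap\bC_j}h(\theta_j)\,J\p\,d\HH^m\leq\mu_j(\bC_j).
\]
Comparing with \eqref{e:upper}, we find
\begin{equation}\label{e:tilt}
\int_{\bC_j}(1-J\p)\,d\|R_j\|\to0,\qquad\int_{\Omega_j}\Big|\sum_ih(|a_i|)-h(|\vartheta|)\Big|\,dx\to0.
\end{equation}
It follows that $a\to|\vartheta|$ in measure. The formula for $h$ also gives
\[
\sum_ih(|a_i|)\geq a+\frac{a}{1+|a_1|}.
\]
Since $|a_1|\leq a$ and $\vartheta\neq0$, we deduce that $|a_1|\to|\vartheta|$ in measure. Hence there are $\varepsilon_j\to0$ and sets $G_j\subset\Omega_j$ with $|\Omega_j\setminus G_j|\to0$ such that
\begin{equation}\label{e:onesheet}
\big||a_1|-|\vartheta|\big|+\sum_{i\geq2}|a_i|+\dist(a_1-\vartheta,\ZZ)\leq\varepsilon_j\qquad\text{on }G_j.
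\end{equation}
For $x\in G_j$, let $(x,v_j(x))$ be the point which carries $a_1(x)$.

\medskip\noindent\textbf{Most of these points lie on a Lipschitz graph.}
Fix a smooth $1$-periodic function $\varphi$ which equals $0$ near $\ZZ$ and $1$ near $\vartheta+\ZZ$. For each coordinate $y^q$ of $W^\perp$, write $\p_\#(\hat R_j\res\{y^q>t\})=f_j^{q,t}\cur W$, and define
\[
w_j^q(x):=-t_j+\int_{-t_j}^{t_j}\varphi\big(f_j^{q,t}(x)\big)\,dt.
\]
Let $j$ be large. By \eqref{e:onesheet}, for almost every $x\in G_j$ the integrand is $1$ when $t<v_j^q(x)$ and $0$ when $t>v_j^q(x)$. Thus $w_j=v_j$ almost everywhere on $G_j$.

In $\Omega_j$, the boundary of $f_j^{q,t}\cur W$ is the sum of an integer rectifiable current and a current of mass at most $\|\langle\hat R_j,y^q,t\rangle\|(\bC_j)+o(1)$. The term $o(1)$ comes from the slice at $|y|=t_j$ and is independent of $t$. Lemma \ref{l:BV} a) and the coarea formula give
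\[
|Dw_j^q|(\Omega_j)\leq\Lip(\varphi)\int_{\bC_j}|\nabla^{\mathcal M_j}y^q|\,d\|R_j\|+o(1).
\]
The right side tends to zero by \eqref{e:tilt}, because $|\nabla^{\mathcal M_j}y^q|^2\leq2(1-J\p)$. We apply the Lusin approximation of $BV$ functions \cite[Theorem 5.34]{AFP}. It gives $1$-Lipschitz maps $u_j:\Omega_j\to W^\perp$ with $|\{u_j\neq w_j\}|\lesssim|Dw_j|(\Omega_j)\to0$.

\medskip\noindent\textbf{We conclude.}
Let $\mathbf G_j$ be the current given by the graph of $u_j$ over $\Omega_j$. It has no boundary in $\bB_{12}$. Let $\Sigma_j\subset\mathcal M_j$ be the part of the graph over $G_j\cap\{u_j=v_j\}$. By \eqref{e:onesheet} we have $\mu_j(\Sigma_j)\geq h(|\vartheta|)|\Omega_j|-o(1)$. Hence \eqref{e:upper} and \eqref{e:slab} give
\[
\|R_j\|(\bB_{12}\setminus\Sigma_j)\to0.
\]
Moreover $\|\mathbf G_j\|(\Sigma_j^c)\to0$, and $R_j\res\Sigma_j=a_1\,\mathbf G_j\res\Sigma_j$.

Let $b_j(x)\in\{-1,0,1\}$ be the integer nearest to $a_1(x)-\vartheta$, and put $P_j=b_j\,\mathbf G_j\res\Sigma_j$. This current is integer rectifiable, and $\M(P_j)\leq\omega_m20^m$. By \eqref{e:onesheet},
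\[
\|R_j-P_j-\vartheta\mathbf G_j\|(\bB_{12})\to0.
\]
Rectifiable currents can be approximated in mass by integral currents \cite[4.1.28]{Fed}. We can therefore make $P_j$ integral by a change of mass $o(1)$. The currents $P_j$ and $X_j=R_j-P_j-\vartheta\mathbf G_j$ then show that $\bB_1$ is $\delta$-flat for large $j$. This is a contradiction.
\end{proof}

\section{Proof of the improvement lemma}

\begin{proof}[Proof of Lemma \ref{l:improvement}]
If $r<\Lambda^2\tau$, the conclusion follows from Lemma \ref{l:elementary} a). Assume that $r\geq\Lambda^2\tau$. Let $\delta'>0$ be a small multiple of $\delta$, to be fixed at the end, and let $M=M(N,\delta')$ be given by Proposition \ref{p:flat}. Choose $\lambda_0$ so that
\begin{equation}\label{e:lambda}
\lambda_0\big((K+2D)M^m+1\big)\leq1/M.
\end{equation}
In particular $\lambda K\leq1$ and $\lambda\leq1/D$. Proposition \ref{p:density} then gives $\DD(s)\leq2D$ for $\tau\leq s\leq2r$.

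\medskip\noindent\textbf{We estimate the filling in a flat ball.}
Let $B'$ be a $\delta'$-flat ball of radius $r'\in[\Lambda^2\tau,r/12]$. We claim that
\begin{equation}\label{e:flatfilling}
\FV(\Gamma,6B')\lesssim(1+\delta'K)\,\mu(B').
\end{equation}
Apply Proposition \ref{p:localization} in the ball $6B'$ to the currents $X$ and $P$ of Definition \ref{d:flat}. Let $\mathscr B$ consist of the balls $B_L$ of all the heavy cubes. Then $\mathscr U$ is empty. The selected balls $B_i$ are disjoint and lie in $12B'$, and their radii satisfy $r_i^m\lesssim\|X\|(B_i)$. Hence
\[
\sum_i\FV(\Gamma,6B_i)\leq K\sum_i(6r_i)^m\lesssim K\|X\|(12B')\leq\delta'K(r')^m.
\]
The remaining terms in \eqref{e:localization} are $\lesssim(r')^m$, where we take $\delta'\leq1$. Since $(r')^m\lesssim\mu(B')$, this proves \eqref{e:flatfilling}.

\medskip\noindent\textbf{We count the exceptional cubes.}
Call $L\in\mathscr G(B)$ \emph{extreme} if $\ell(L)<M\tau$ or $\ell(L)>r/(\Lambda M)$. The extreme cubes belong to at most $C(M)$ generations, so
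\begin{equation}\label{e:extreme}
\sum_{L\text{ extreme}}\|R\|(L^*)\leq C(M)\,\mu(2B).
\end{equation}

For the other cubes we use the $2^N$ dyadic systems
\[
\big\{2^i\big([0,1)^N+z+(-1)^i\zeta\big):\ i\in\ZZ,\ z\in\ZZ^N\big\},\qquad\zeta\in\{0,1/3\}^N.
\]
Every ball of radius $s$ lies in a cube of side at most $12s$ from one of these systems. For each non-extreme $L$, choose such a cube $\hat L\supset\bB_{M\ell(L)}(x_L)$. Then $\hat L\subset2B$, and each $\hat L$ is assigned to at most $C(M)$ cubes $L$.

Fix an integer $p=p(M)$ with $2^{-p}\,12\sqrt NM\leq1/M$. For a cube $A_0$ of one of the systems, set
\[
\Delta(A_0):=\sum_A\mu(A)\,|S_A-S_{A_0}|^2=\sum_A\mu(A)\,|S_A|^2-\mu(A_0)\,|S_{A_0}|^2,
\]
where $A$ runs over the descendants of $A_0$ of side $2^{-p}\ell(A_0)$. Fix a maximal cube $A^*\subset2B$ of the system. The sum of $\Delta(A_0)$ over all $A_0\subset A^*$ telescopes. Since $|S|^2\leq m$, it is at most $pm\,\mu(A^*)$. The maximal cubes of each system are disjoint, and therefore
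\[
\sum_{L\text{ non-extreme}}\Delta(\hat L)\leq C(M)\,\mu(2B).
\]
Call a non-extreme cube $L$ \emph{oscillating} if $\Delta(\hat L)>\ell(L)^m/M$. The density bound gives $\|R\|(L^*)\lesssim\ell(L)^m$. Hence
\begin{equation}\label{e:oscillating}
\sum_{L\text{ oscillating}}\|R\|(L^*)\leq C(M)\,\mu(2B).
\end{equation}

\noindent\textbf{We cover the remaining heavy cubes.}
Let $L\in\mathscr G(B)$ be neither extreme nor oscillating, and suppose that $\|R\|(L^*)\geq\eta\,\ell(L)^m$. We check the hypotheses of Proposition \ref{p:flat} with $x_0=x_L$ and $\ell=\ell(L)$. Condition i) holds because $L^*\subset B_L$ and $\DD\leq2D$. Condition ii) follows from \eqref{e:lambda}. Condition iii) holds with $\overline S=S_{\hat L}$ and the descendants of $\hat L$ used to define $\Delta(\hat L)$.

We obtain a $\delta'$-flat ball which contains $B_L$ and lies in $2B$. Its radius is in $[\Lambda^2\tau,r/12]$. Let $\mathscr B$ be the family of these balls, one for each such cube $L$.

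Apply Proposition \ref{p:localization} in $B$, with $X=R$, $P=0$ and this family. Every cube of $\mathscr U$ is extreme or oscillating. By \eqref{e:flatfilling}, \eqref{e:extreme} and \eqref{e:oscillating},
\[
\FV(\Gamma,B)\leq C(M)\,\mu(2B)+C(N)(1+\delta'K)\sum_i\mu(B_i).
\]
The balls $B_i$ are disjoint, so the last sum is at most $\mu(2B)$. The constant $C(N)$ does not depend on $\delta'$, $M$ or $K$. We choose $\delta'=\min\{1,\delta/C(N)\}$, and the lemma follows.
\end{proof}

\end{document}
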